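\documentclass{amsart}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\Vac{\mathbb V}
\newcommand\g{\mathfrak g}
\newcommand\gtw{\g^{\mathrm{tw}}}
\newcommand\gout{\g_{\mathrm{out}}}
\newcommand\m{\mathfrak m}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\ee{\mathbf e}
\DeclareMathOperator\CB{CB}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Op{Op}
\DeclareMathOperator\Wr{Wr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

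\title[The spectrum of the twisted WZW model]
{The spectrum of the twisted Wess--Zumino--Witten model
on an elliptic curve at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the joint spectrum of the elliptic $sl_N$ Gaudin model, that is,
the central characters for which the twisted WZW model of Kuroki and Takebe has
non-zero conformal blocks at the critical level. The rank, the elliptic curve,
the marked points and the finite-dimensional irreducible representations are
arbitrary. The spectrum consists of the opers with apparent singularities whose
monodromy is isotypic, and the multiplicities are given by local degrees of a
Wronski map on a punctual Quot scheme. When the total degree of the
representations is prime to $N$, the space of states is free of rank $N$ over
the ring of functions on the scheme of these opers. For the XYZ Gaudin model we
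find the dimension of the space of conformal blocks for every central character.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Kuroki and Takebe \cite{KT} attached a twisted WZW model to a rigid
$sl_N$-bundle on an elliptic curve $X$ and found the elliptic Gaudin model in it
at the critical level. Their Theorem 2.4, which concerns $N=2$, identifies the
conformal blocks having a given central character with a joint eigenspace of the
XYZ Gaudin Hamiltonians. It leaves open when these spaces are non-zero and how
large they are.

The purpose of this paper is to solve this spectral problem for all $N$. Place
irreducible representations $V_{\lambda_1},\dots,V_{\lambda_L}$ at distinct
points $z_1,\dots,z_L$ of $X$, and let $V$ be their tensor product. Let $n$ be
the total number of boxes of the partitions $\lambda_i$, and put
$p=N/\gcd(n,N)$. A joint eigenvalue of the Gaudin operators on $V$ is an
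\emph{oper of type $(z,\lambda)$}: a differential operator of order $N$ with
elliptic coefficients, whose exponents at $z_i$ are prescribed by $\lambda_i$
and whose solutions contain no logarithms. We prove the following, with no
genericity assumption on $X$ or on the $z_i$.
\begin{enumerate}
\item An oper of type $(z,\lambda)$ is an eigenvalue if and only if it is
\emph{isotypic}, which means that the $p$-th powers of its monodromies along the
two periods are unipotent in $PGL_N$. The dimension of every generalized
eigenspace is given by a local degree of a Wronski map
(Theorem~\ref{thm:spectrum}).
\item If one of the two monodromy matrices of an isotypic oper has a cyclic
vector, then its space of conformal blocks has dimension $p$
(Theorem~\ref{thm:regular}).
\item If $\gcd(n,N)=1$, then $V$ is free of rank $N$ over the ring of functions
on the scheme of opers of type $(z,\lambda)$ (Theorem~\ref{thm:coprime}).
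\item For $N=2$, every space of conformal blocks in \cite[Theorem 2.4]{KT} has
dimension $0$, $1$ or $2$, and the monodromy decides which
(Theorem~\ref{thm:xyz}).
\end{enumerate}

Our first motivation is the comparison with the Riemann sphere. There the Gaudin
model was related to the critical level by Feigin, Frenkel and Reshetikhin
\cite{FFR}. Its spectrum consists of all opers with the given exponents and
trivial monodromy. This was conjectured by Frenkel \cite{Fr1} and proved by
Mukhin, Tarasov and Varchenko \cite{MTV} in type A and by Rybnikov \cite{Ry} in
general. On an elliptic curve the local conditions cannot suffice. For $N=2$ and
even $n$, for instance, the opers of type $(z,\lambda)$ form a curve
\cite{CWW}, while the spectrum is finite. Table~\ref{table} shows what takes the
place of each ingredient of the rational theory.

\begin{table}[ht]
\caption{The rational and the elliptic Gaudin models}\label{table}
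\begin{tabular}{|l|l|l|}
\hline
 & Riemann sphere & elliptic curve\\ \hline
symmetry & $GL_N$ & finite Heisenberg group\\ \hline
monodromy & trivial & isotypic\\ \hline
solutions & polynomials & generalized theta functions\\ \hline
spaces of solutions & Schubert cell & punctual Quot scheme\\ \hline
Wronskians & affine space & complete linear system\\ \hline
\end{tabular}
\end{table}

A second motivation is the problem of completeness for elliptic spin chains. For
$N=2$, Sklyanin and Takebe constructed eigenvectors by the Bethe ansatz
\cite{ST1}. They also gave a formal separation of variables \cite{ST2}, and
studied the spectral problem in detail for one marked point, where it leads to
the Lam\'e equation. The dynamical elliptic Gaudin model, whose Hamiltonians are
differential operators, is a different system. For it Thompson and Varchenko
\cite{TV} introduced a Wronski map on pairs of theta functions, and opers with
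prescribed Floquet multipliers appear in the recent work of Koroteev \cite{Ko}.
A $Q$-system for the XYZ chain itself is the subject of \cite{XYZ}. We know of
no earlier determination of the spectrum of the elliptic Gaudin model for
arbitrary points and representations, even when $N=2$.

A third motivation is the counting of Fuchsian equations on a torus. In their
study of the Toda system, Chen and Lin \cite{CL} showed by B\'ezout's theorem
that for $N=3$ and $3\nmid n$ there are at most $\frac13\dim V$ opers of type
$(z,\lambda)$. By (3), their number counted with multiplicity is exactly
$\frac1N\dim V$ whenever $\gcd(n,N)=1$.

Two ideas of the proof are taken from \cite{MTV}: the comparison of the spectrum
with a Wronski map, and the passage from vector representations to arbitrary
ones by collision of points. The monodromy condition has a different origin.
Once collisions are allowed, the marked points range over a compact linear
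system, so the eigenvalues of the monodromy are constant by Liouville's theorem.
A dimension count then forces the monodromy to be isotypic, and the
irreducibility of the punctual Quot scheme shows that all isotypic opers occur.
The main results that we quote are Theorem~\ref{thm:FFG} and
Theorem~\ref{thm:quot}.

The paper is arranged as follows. In \S\ref{sec:blocks} we define the higher
Gaudin operators and relate them to conformal blocks. In \S\ref{sec:opers} we
parametrize the isotypic opers by punctual Quot schemes. The spectrum is
determined in \S\ref{sec:spectrum}, and the dimensions of the spaces of
conformal blocks are computed in \S\ref{sec:dimension}. What remains open is
stated in \S\ref{sec:remarks}. Two auxiliary computations are placed in the
appendices.

\section{Conformal blocks and Gaudin operators}\label{sec:blocks}

This section extends the construction of \cite[\S2]{KT} to $sl_N$, by the method
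of \cite{FFR}. The level is $-N$ throughout.

\subsection{The twisted bundle and its coinvariants}

Let $\Lambda=\Z+\tau\Z$ with $\operatorname{Im}\tau>0$, and put $X=\C/\Lambda$
and $\g=sl_N(\C)$, $N\ge2$. Let $\varepsilon$ be any primitive $N$-th root of
unity; in \cite{KT} it is $\exp(2\pi\sqrt{-1}/N)$. Take
$\alpha,\beta\in GL_N(\C)$ with $\alpha^N=\beta^N=1$ and
$\alpha\beta=\varepsilon\beta\alpha$. The sections of the bundle $\gtw$ are the
$\g$-valued functions satisfying
\[
 \varphi(t+1)=\alpha\varphi(t)\alpha^{-1},\qquad
 \varphi(t+\tau)=\beta\varphi(t)\beta^{-1}.
\]
The matrices $\beta^a\alpha^b$ split $\gtw$ into non-trivial line bundles of
degree zero, so $H^0(X,\gtw)=H^1(X,\gtw)=0$. Hence for $a\in\g$ and $k\ge0$
there is a unique section
\[
 r_{a,k}(t)=a\,t^{-k-1}+r^+_{a,k}(t)
\]
which is holomorphic off $\Lambda$ and for which $r^+_{a,k}$ is regular at $0$.
Its translates are sections as well.

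Let $z_1,\dots,z_L\in\C$, $L\ge1$, be distinct modulo $\Lambda$, and put
$\xi_i=t-z_i$. By a \emph{jet module} we mean a finite-dimensional module $M$
over $\bigoplus_i\g[[\xi_i]]$ which is killed by all $\xi_i^K\g[[\xi_i]]$ for
some $K$. Let $\Ind M$ be the induced module over the central extension of
$\bigoplus_i\g((\xi_i))$. Let $\gout$ be the Lie algebra of meromorphic sections
of $\gtw$ with poles only at the marked points. By the vanishing of cohomology
it is complementary to $\bigoplus_i\g[[\xi_i]]$, so that
\[
 \Ind M/\gout\Ind M\cong M
\]
as in \cite[\S1.2]{KT}. We write $[v]\in M$ for the class of $v\in\Ind M$.

Place the vacuum module $\Vac$ at a further point $u$, with local coordinate
$\xi=t-u$. The coinvariants of $\Vac\otimes\Ind M$ are again $M$. We denote the
class of $\Phi\otimes v$ by $\langle\Phi,v\rangle_u$; it equals $[v]$ when
$\Phi$ is the vacuum vector. With $a[k]=a\otimes\xi^k$, the Ward identity for
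$r_{a,k}(t-u)$ reads
\begin{equation}\label{eq:ward}
 \langle a[-k-1]\Phi,v\rangle_u
 =-\langle r^+_{a,k}(\xi)\Phi,v\rangle_u-\langle\Phi,r_{a,k}(t-u)v\rangle_u .
\end{equation}
Let $Y_i(\Phi,x)$ be the vertex operator $Y(\Phi,x)$ acting on $\Ind M$ through
the $i$-th copy of the affine Lie algebra.

\begin{lem}\label{lem:insertion}
Let $\Phi\in\Vac$.
\begin{enumerate}
\item The operator $\langle\Phi,\cdot\,\rangle_u$ on $M$ is the action of a
non-commutative polynomial in the sections $r_{a,k}(t-u)$, whose coefficients do
not depend on $u$, $L$, $z_i$ or $M$.
\item For $v\in\Ind M$, the function $\langle\Phi,v\rangle_u$ is meromorphic in
$u$ with poles in $\bigcup_i(z_i+\Lambda)$. Its Laurent expansion at $u=z_i+x$
is $[Y_i(\Phi,x)v]$.
\end{enumerate}
\end{lem}

\begin{proof}
The section $r_{a,k}(t-u)$ is regular at the $z_i$ and so preserves $M$. The
algebra $\g[[\xi]]$ preserves the PBW filtration of $\Vac$. Thus (1) follows
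from \eqref{eq:ward} by induction on this filtration. The proof of (2) is given
in Appendix~\ref{app:expansion}.
\end{proof}

\subsection{Higher Sugawara operators}

For a partition $\mu$ with at most $N$ parts, let $V_\mu$ be the irreducible
polynomial representation of $GL_N$ with highest weight $\mu$, and put
\[
 s_k(\mu)=\mu_{N+1-k}+k-1-|\mu|/N\qquad(k=1,\dots,N).
\]

\begin{thm}[Feigin--Frenkel \cite{FF,Fr2}, Frenkel--Gaitsgory \cite{FG}]
\label{thm:FFG}
There are $\g[[\xi]]$-invariant vectors $S_j\in\Vac$ of degree $j=2,\dots,N$
with the following properties. The coefficients of the $Y(S_j,x)$ topologically
generate the center of the completed enveloping algebra. If $R$ is the image of
the center in the endomorphism algebra of the Weyl module $\Ind V_\mu$, then
\[
 \partial_x^N+\sum_{j=2}^N Y(S_j,x)\,\partial_x^{N-j}
\]
annihilates a series in $x^{s_k(\mu)}(1+xR[[x]])$ for each $k=1,\dots,N$.
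\end{thm}

The first assertion is the identification of the center with the functions on
$PGL_N$-opers on the punctured disc. The second is the fact that the center acts
on a Weyl module through the functions on $\mu$-regular opers
\cite[Theorem 1]{FG}. We have written opers as scalar operators, and used the
outer automorphism to normalize the identification so that $\mu$ appears rather
than its dual.

Define the \emph{Gaudin operators} on a jet module $M$ by
$S_j(u)=\langle S_j,\cdot\,\rangle_u$. By Lemma~\ref{lem:insertion}(1) they are
compatible with submodules and quotients, and they are unchanged when $u$ and
all the $z_i$ are translated together. Our main example is
\[
 V=V_\lambda=V_{\lambda_1}\otimes\dots\otimes V_{\lambda_L},
\]
where $\lambda=(\lambda_1,\dots,\lambda_L)$ is a sequence of non-empty
partitions and $\g[[\xi_i]]$ acts on the $i$-th factor by evaluation at
$\xi_i=0$. The trivial $\g$-module is included as $V_{(1^N)}$. We put
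\[
 n=\sum_i|\lambda_i|,\qquad d=\gcd(n,N),\qquad p=N/d,\qquad m=n/d .
\]
For $N=2$, the operator $-S_2(u)$ is the generating function $\hat\tau(u)$ of
the XYZ Gaudin Hamiltonians \cite[Lemma 2.2]{KT}.

\begin{lem}\label{lem:gaudin}
The $S_j(u)$ are elliptic functions of $u$ and commute with each other. On $V$
they also commute with $\alpha$ and $\beta$. Any subspace of $V$ or $V^*$ which
is invariant under $\alpha$ and $\beta$ has dimension divisible by $p$.
\end{lem}

\begin{proof}
Moving $u$ by a period changes the trivialization of $\gtw$ at $u$ by a constant
inner automorphism, which fixes $S_j$. This gives the ellipticity. By
Lemma~\ref{lem:insertion}(2) the Laurent coefficients at $z_1$ are induced by
central elements, which gives the commutativity. Conjugation by $\alpha$ or
$\beta$ is an automorphism of $\gtw$ and fixes $S_j$, which gives the second
assertion. Finally $\alpha\beta=\varepsilon^n\beta\alpha$ on $V$, and
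$\varepsilon^n$ has order $p$. Taking determinants on an invariant subspace, we
get the last assertion.
\end{proof}

\subsection{Opers and conformal blocks}

\begin{defn}
An \emph{oper} is an operator
$\cD=\partial_t^N+\sum_{j=2}^Nq_j(t)\partial_t^{N-j}$ with elliptic
coefficients. It is \emph{of type $(z,\lambda)$} if its poles lie in
$\bigcup_i(z_i+\Lambda)$ and it has a solution
$\xi_i^{s_k(\lambda_i)}(1+O(\xi_i))$ in power series for all $i$ and $k$. It is
an \emph{eigenvalue} on $M$ if the operators $S_j(u)-q_j(u)$ have a non-zero
common kernel. We denote the joint generalized eigenspace by $M[\cD]$.
\end{defn}

If an operator with coefficients in a commutative $\C$-algebra has such formal
solutions, then Cramer's rule shows that $q_j=O(\xi_i^{-j})$ and that its
indicial polynomial is $\prod_k(s-s_k(\lambda_i))$. In particular, over $\C$ the
singularities are regular and the series converge.

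A central character is a collection $\chi$ of formal series
$q_{i,j}(x)\in\C((x))$. Following \cite{KT}, divide $\Ind V$ by the images of
the coefficients of all $Y_i(S_j,x)-q_{i,j}(x)$. The \emph{space of conformal
blocks} $\CB(\chi)$ consists of the $\gout$-invariant linear functionals on this
quotient. Let $\cB\subset\End V$ be the algebra generated by the Gaudin
operators.

\begin{prop}\label{prop:blocks}
\begin{enumerate}
\item The operator $\partial_t^N+\sum_jS_j(t)\partial_t^{N-j}$ annihilates a
series in $\xi_i^{s_k(\lambda_i)}(1+\xi_i\cB[[\xi_i]])$ for all $i$ and $k$.
Hence every eigenvalue on $V$ is of type $(z,\lambda)$.
\item We have $\CB(\chi)\ne0$ if and only if $\chi$ consists of the Laurent
expansions at the $z_i$ of one eigenvalue $\cD$ on $V$. In that case $\CB(\chi)$
is the $\cD$-eigenspace in $V^*$, and we denote it by $\CB(\cD)$.
\end{enumerate}
\end{prop}

\begin{proof}
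By Lemma~\ref{lem:insertion}(2), the field $Y_i(S_j,x)$ acts on the coinvariants
$V$ as $S_j(z_i+x)$. So (1) follows from Theorem~\ref{thm:FFG}. It also follows
that $\CB(\chi)$ is the space of $\phi\in V^*$ with
$\phi\circ S_j(z_i+x)=q_{i,j}(x)\phi$ for all $i,j$. By analytic continuation a
non-zero such $\phi$ is an eigenvector of all $S_j(u)$, which proves (2).
\end{proof}

\section{Isotypic opers and theta functions}\label{sec:opers}

In this section we study the opers alone, with $N$ and $n$ fixed. We write
$\ee(t)=\exp(2\pi\sqrt{-1}\,t)$.

\subsection{Monodromy}

The local monodromies of an oper of type $(z,\lambda)$ are scalar $N$-th roots
of unity. Hence its monodromies $A_1$ and $A_2$ along the periods $1$ and $\tau$
are well defined up to conjugation and such scalars.

\begin{defn}
An oper of type $(z,\lambda)$ is \emph{isotypic} if each of $A_1^p$ and $A_2^p$
has only one eigenvalue. It has \emph{regular monodromy} if $A_1$ or $A_2$ has a
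cyclic vector.
\end{defn}

Fix $\gamma\in\C^\times$. The entire functions with
\begin{equation}\label{eq:theta}
 w(t+1)=w(t),\qquad \ee(nt)\,w(t+\tau)=\gamma\,w(t)
\end{equation}
are the sections of a line bundle of degree $n$. Let $P\cong\PP^{n-1}$ be the
corresponding linear system. Any effective divisor of degree $n$ belongs to $P$
for a suitable $\gamma$. We call $w\in P$ \emph{reduced} if its zeros are
simple; the reduced $w$ form a dense Zariski open set. If $w$ has divisor
$\sum n_iz_i$, let $\Op(w)$ be the set of opers which are of type $(z,\lambda)$
for some $\lambda$ with $|\lambda_i|=n_i$. This $\lambda$ is determined by $w$
and the exponents.

Define operators on entire functions by
\[
 T_1f(t)=f(t+1),\qquad T_2f(t)=\ee(nt/N)f(t+\tau).
\]
Then $T_1T_2=\ee(n/N)T_2T_1$, and $\ee(n/N)$ has order $p$. Hence $T_1^p$ and
$T_2^p$ commute with both operators. A space of entire functions is called
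\emph{invariant} if $T_1$ and $T_2$ preserve it.

\begin{lem}\label{lem:solutions}
For $w\in P$, the map $\cD\mapsto U=w^{1/N}\ker\cD$ is a bijection from $\Op(w)$
to the set of $N$-dimensional invariant spaces with Wronskian proportional to
$w$. Up to $N$-th roots of unity, $T_1$ and $T_2$ act on $U$ as $A_1$ and
$\gamma^{1/N}A_2$.
\end{lem}

\begin{proof}
The numbers $s_k(\lambda_i)+n_i/N$ are non-negative integers. So
$w^{1/N}\ker\cD$ is a local system of holomorphic functions on all of $\C$, and
therefore consists of entire functions. Its Wronskian is $w$, because that of
$\ker\cD$ is constant. The statement on $T_1$ and $T_2$ follows from
\eqref{eq:theta}.

Conversely, let $U$ be invariant with Wronskian $w$. The orders of vanishing at
$z_i$ of the elements of $U$ have the form $(\lambda_i)_{N+1-k}+k-1$, where
$\lambda_i$ is a partition of the order $n_i$ of the Wronskian. The monic
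operator annihilating $w^{-1/N}U$ is regular off the zeros of $w$, has no term
$\partial_t^{N-1}$, and has elliptic coefficients by the invariance of $U$. Thus
it is an oper of type $(z,\lambda)$.
\end{proof}

We denote by $\cD_U$ the oper corresponding to $U$.

\subsection{Punctual Quot schemes}

\begin{thm}[Baranovsky \cite{Ba}, Ellingsrud--Lehn \cite{EL}]\label{thm:quot}
For $m,l\ge1$, the punctual Quot scheme, which parametrizes the quotient modules
of length $l$ of $\C[[x,y]]^{\oplus m}$, is irreducible of dimension $ml-1$.
\end{thm}

We always give this scheme its reduced structure. For
$c=(c_1,c_2)\in(\C^\times)^2$, let $\Theta_c$ be the space of entire functions
killed by some powers of $T_1^p-c_1$ and $T_2^p-c_2$. Let $Q(c,l)$ be the set of
its invariant subspaces of dimension $pl$.

\begin{lem}\label{lem:quot}
Every non-zero finite-dimensional invariant subspace of $\Theta_c$ belongs to
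some $Q(c,l)$. The set $Q(c,l)$ is a closed subvariety of the Grassmannian of a
finite-dimensional space of functions, and it is isomorphic to the variety in
Theorem~\ref{thm:quot}. For $U\in Q(c,l)$ we have
$\det(T_k|_U)=((-1)^{p-1}c_k)^l$, $k=1,2$.
\end{lem}

\begin{proof}
Choose $a$ with $a^p=c_1$, and let $\Theta'$ be the generalized $a$-eigenspace
of $T_1$ in $\Theta_c$. The operator $T_2$ permutes the $p$ generalized
eigenspaces of $T_1$ cyclically. Hence the finite-dimensional invariant
subspaces are exactly the spaces
\[
 U=U'\oplus T_2U'\oplus\dots\oplus T_2^{p-1}U',
\]
where $U'\subset\Theta'$ is a finite-dimensional subspace preserved by the
commuting operators $x=T_1-a$ and $y=T_2^p-c_2$. This gives the first assertion
and the determinants.

Since $T_2^pf(t)$ is a constant multiple of $\ee(mt)f(t+p\tau)$, the common
kernel of $x$ and $y$ is the space of sections of a line bundle $\mathcal L$ of
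degree $m$ on $\C/(\Z+p\tau\Z)$. Put $R_l=\C[x,y]/(x,y)^l$, and let $\Theta'_l$
be the subspace of $\Theta'$ killed by $(x,y)^l$. It is the space of
$\C[x,y]$-linear maps from $R_l$ to the entire functions. Such a map is the same
thing as a section of $\mathcal L\otimes\mathcal U$, where $\mathcal U$ is a
flat bundle with fiber $R_l^*$ and unipotent monodromy. As
$\mathcal L\otimes\mathcal U$ is an iterated extension of copies of $\mathcal L$
and $H^1(\mathcal L)=0$, we get $\dim\Theta'_l=m\dim R_l$.

The socle of $\Theta'_l$ has dimension $m$, so the dual $R_l$-module has $m$
generators. By its dimension it is $R_l^{\oplus m}$. Any $U'$ of dimension $l$
lies in $\Theta'_l$, and $U'\mapsto(U')^*$ is the required isomorphism.
\end{proof}

\subsection{The Wronski map}

The Wronskian of an $N$-dimensional invariant space $U$ satisfies
\[
 w(t+1)=\det(T_1|_U)\,w(t),\qquad \ee(nt)\,w(t+\tau)=\det(T_2|_U)\,w(t).
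\]
Let $Z$ be the disjoint union of the $d^2$ varieties $Q(c,d)$ on which these
determinants are $1$ and $\gamma$. We obtain the \emph{Wronski map}
$\Wr\colon Z\to P$. By Lemma~\ref{lem:solutions}, the fiber $\Wr^{-1}(w)$ is the
set of isotypic opers in $\Op(w)$.

\begin{lem}\label{lem:wronski}
The map $\Wr$ is a finite morphism, and it maps each component of $Z$ onto $P$.
The substitutions
\begin{equation}\label{eq:translations}
 f(t)\mapsto f(t+1/n),\qquad f(t)\mapsto\ee(t/N)f(t+\tau/n)
\end{equation}
generate a group of automorphisms of $Z$ which is transitive on the components.
Each of them translates $\cD_U$ and the divisor of $\Wr U$ by the same amount.
\end{lem}

\begin{proof}
The Wronskian is linear in the Pl\"ucker coordinates and never vanishes
identically. So $\Wr$ is a morphism and $\Wr^*\cO(1)$ is ample, whence $\Wr$ is
finite. Each component has dimension $md-1=\dim P$, so it maps onto $P$. The
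first substitution changes the action of $(T_1,T_2)$ to that of
$(T_1,\ee(-1/N)T_2)$, and the second changes it to that of $(\ee(1/N)T_1,T_2)$.
Thus they multiply $c_2$ and $c_1$, respectively, by primitive $d$-th roots of
unity. The last assertion is clear from $\ker\cD_U=(\Wr U)^{-1/N}U$.
\end{proof}

For $U\in Z$, the \emph{local degree} $\deg_U\Wr\ge1$ is the number of points
close to $U$ in the fiber over a general point close to $\Wr U$.

\section{The spectrum}\label{sec:spectrum}

We now let the marked points move in the linear system $P$. Let $f^\mu$ be the
number of standard tableaux of shape $\mu$, and put
$f^\lambda=\prod_if^{\lambda_i}$. For $w\in P$ and $\cD\in\Op(w)$ of type
$(z,\lambda)$, define
\[
 \nu_w(\cD)=f^\lambda\dim V_\lambda[\cD].
\]
This does not depend on the lifts $z_i\in\C$, since a change of lift conjugates
the Gaudin operators by an element of $GL_N$ acting on the $i$-th factor. By
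Proposition~\ref{prop:blocks} and Schur--Weyl duality,
$\sum_\cD\nu_w(\cD)=N^n$. We call the list of opers with these multiplicities
the \emph{spectrum at $w$}. For reduced $w$ it is the spectrum on
$(\C^N)^{\otimes n}$.

\subsection{Collision of the marked points}\label{sec:collision}

The following is a local form of the family of modules used in \cite{MTV}. Let
$w_0\in P$ have divisor $\sum n_iz_i$. Take small discs $\Delta_i$ around the
$z_i$, and let $\Omega\subset\C$ be the complement of their closures and of the
translates of these by $\Lambda$. Let $\mathfrak S=\prod_i\mathfrak S_{n_i}$.
The quotient map
\[
 \pi\colon\prod_i\Delta_i^{n_i}\to\prod_i\operatorname{Sym}^{n_i}\Delta_i
\]
is finite and flat, so $(\pi_*\cO\otimes(\C^N)^{\otimes n})^{\mathfrak S}$ is a
vector bundle of rank $N^n$. Let $\cV$ be its restriction to a small
neighborhood $P_0$ of $w_0$ in $P$.

A holomorphic function $\varphi\colon\bigsqcup_i\Delta_i\to\g$ acts on $\cV$ by
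$\sum_{s=1}^n\varphi(t_s)^{(s)}$. Here $t_1,\dots,t_n$ are the coordinates on
$\prod_i\Delta_i^{n_i}$, and the superscript indicates the tensor factor. The
polynomials of Lemma~\ref{lem:insertion}(1) therefore define endomorphisms
$S_j(u)$ of $\cV$, holomorphic in $(w,u)\in P_0\times\Omega$. Near a reduced
$w$, the bundle $\cV$ is trivial with fiber $(\C^N)^{\otimes n}$, and these are
the Gaudin operators for the zeros of $w$. By continuity they commute on all of
$P_0$.

\begin{lem}\label{lem:fiber}
The fiber $\cV|_{w_0}$ is a jet module. Its composition factors are the
$V_\lambda$ with $|\lambda_i|=n_i$, and $V_\lambda$ occurs $f^\lambda$ times.
\end{lem}

\begin{proof}
The product of the $t-t_s$ over the coordinates belonging to $\Delta_i$ is a
polynomial in $t$ with coefficients in $\cO_{P_0}$, and it vanishes at each of
these $t_s$. At $w_0$ it equals $\xi_i^{n_i}$. So a function $\varphi$ which is
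divisible by $\xi_i^{n_i}$ on each $\Delta_i$ acts by zero on the fiber.

By Chevalley's theorem the fiber of $\pi_*\cO$ is the regular representation of
$\mathfrak S$. Hence, as a module over the constants $\g^{\oplus L}$, the fiber
$\cV|_{w_0}$ is
$\bigotimes_i(\C^N)^{\otimes n_i}=\bigoplus_\lambda V_\lambda^{\oplus f^\lambda}$.
Finally, the image of $\bigoplus_i\xi_i\g[\xi_i]$ is the nilpotent radical of
$\bigoplus_i\g[\xi_i]/(\xi_i^{n_i})$, so it acts by zero on every composition
factor.
\end{proof}

\begin{lem}\label{lem:continuity}
Let $w_k\to w_0$ with $w_k$ reduced. After passing to a subsequence, the spectra
at $w_k$ can be ordered so that they converge term by term, locally uniformly on
$\Omega$, to the spectrum at $w_0$.
\end{lem}

\begin{proof}
Trivialize $\cV$ near $w_0$, and choose unitary bases in which all the $S_j(u)$
at $w_k$ are triangular. A subsequence of these bases converges, and then so do
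the diagonal entries. The limits are the eigenvalues on $\cV|_{w_0}$, which form
the spectrum at $w_0$ by Lemma~\ref{lem:fiber}.
\end{proof}

\subsection{Monodromy of the eigenvalues}

\begin{prop}\label{prop:isotypic}
For every $w\in P$, all opers in the spectrum at $w$ are isotypic.
\end{prop}

\begin{proof}
For reduced $w$ and $k=1,2$, consider the polynomial
\[
 \Pi_k(w;s)=\prod_{\cD\in\Op(w)}\det\bigl(s-A_k(\cD)^N\bigr)^{\nu_w(\cD)}.
\]
Let $w_0\in P$ be arbitrary. Fix a path in $\Omega$ representing the $k$-th
period, and let $\mathbf A_k(w)$ be the monodromy along it of the equation
\[
 \psi^{(N)}(u)+\sum_jS_j(u)\psi^{(N-j)}(u)=0,\qquad\psi(u)\in\cV|_w .
\]
It is holomorphic in $w\in P_0$. Putting the $S_j(u)$ in triangular form, we see
that $\Pi_k(w;s)=\det(s-\mathbf A_k(w)^N)$ for reduced $w\in P_0$. So the
coefficients of $\Pi_k$ extend to holomorphic functions on the projective space
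$P$, and they are constant.

Now let $\cD_U$ belong to the spectrum at a reduced $w$. Decompose $U$ into
joint generalized eigenspaces of $T_1^p$ and $T_2^p$:
\[
 U=U_1\oplus\dots\oplus U_r,\qquad U_h\in Q(c^{(h)},l_h),\qquad
 l_1+\dots+l_r=d.
\]
By the previous paragraph and Lemma~\ref{lem:solutions}, the $c^{(h)}$ lie in a
finite set independent of $w$. So only finitely many collections
$(c^{(h)},l_h)_h$ occur. For each of them, the Wronskian of the direct sum is a
morphism $\prod_hQ(c^{(h)},l_h)\to P$ from a projective variety of dimension
\[
 \sum_{h=1}^r(ml_h-1)=n-r.
\]
If $r\ge2$, its image is a proper closed subset of $P$. For reduced $w$ outside
these finitely many images we must have $r=1$, which says that $\cD_U$ is
isotypic. Having only one eigenvalue is a closed condition on a matrix, so
Lemma~\ref{lem:continuity} extends the conclusion to every $w$.
\end{proof}

\subsection{Multiplicities}

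In view of Proposition~\ref{prop:isotypic}, all the spectra are described by the
function $\nu(U)=\nu_{\Wr U}(\cD_U)$ on $Z$. Let $P^\circ$ be a dense Zariski
open set of reduced $w$ over which $\Wr$ is an unramified covering.

\begin{lem}\label{lem:multiplicity}
We have $\nu(U)=p\deg_U\Wr$ for all $U\in Z$.
\end{lem}

\begin{proof}
The variety $Z$ is compact, and a point $U$ is determined by the pair
$(\Wr U,\cD_U)$, which depends continuously on it. So the convergence in
Lemma~\ref{lem:continuity} is convergence in $Z$. It follows that $\nu$ is
locally constant on $\Wr^{-1}(P^\circ)$. This set meets each component of $Z$ in
a connected set, by Theorem~\ref{thm:quot}. Moreover $\nu$ is invariant under
\eqref{eq:translations}, because the Gaudin operators are invariant under
translations. By Lemma~\ref{lem:wronski}, therefore, $\nu$ takes a single value
$\nu_0$ on $\Wr^{-1}(P^\circ)$. Applying Lemma~\ref{lem:continuity} once more,
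with $w_k\in P^\circ$, we get
\[
 \nu(U)=\nu_0\deg_U\Wr\qquad\text{for all }U\in Z.
\]

The spectrum is not empty, so $\nu_0>0$. By Lemma~\ref{lem:gaudin}, $p$ divides
$\nu_0$. For the converse, write $n=k_1+\dots+k_L$ in any way with
$1\le k_i\le N$. Choose distinct points $z_i$, and translate them together so
that $\sum k_iz_i$ belongs to $P$. Take $\lambda_i=(1^{k_i})$. Then
$f^\lambda=1$, so $\nu_0$ divides the dimension of each generalized eigenspace
of $V_\lambda$. Hence it divides $\dim V_\lambda=\prod_i\binom N{k_i}$. By
Lemma~\ref{lem:gcd}, $\nu_0$ divides $p$.
\end{proof}

Together with Propositions \ref{prop:blocks} and \ref{prop:isotypic}, this
proves our main result.

\begin{thm}\label{thm:spectrum}
Let $N$, $\varepsilon$, $\tau$, the distinct points $z_i$ and the partitions
$\lambda_i$ be arbitrary. The eigenvalues of the Gaudin operators on $V_\lambda$
are exactly the isotypic opers of type $(z,\lambda)$. Equivalently,
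$\CB(\chi)\ne0$ if and only if $\chi$ consists of the Laurent expansions of such
an oper. For such an oper $\cD=\cD_U$ we have
\[
 \dim V_\lambda[\cD]=\frac{p}{f^\lambda}\,\deg_U\Wr ,
\]
where $\Wr$ is the Wronski map to the linear system of $\sum|\lambda_i|z_i$.
\end{thm}

\begin{cor}\label{cor:generic}
The eigenvalues and their algebraic multiplicities do not depend on
$\varepsilon$. For $w\in P^\circ$, the Gaudin operators on $(\C^N)^{\otimes n}$
are diagonalizable, with $N^n/p$ distinct eigenvalues of multiplicity $p$.
\end{cor}

\begin{proof}
The Wronski map does not involve $\varepsilon$. For $w\in P^\circ$ each
generalized eigenspace has dimension $p$, so it is irreducible under $\alpha$
and $\beta$ by Lemma~\ref{lem:gaudin}. By Schur's lemma the Gaudin operators are
scalars on it.
\end{proof}

\section{Dimensions of the spaces of conformal blocks}\label{sec:dimension}

In this section we pass from generalized eigenspaces to eigenspaces, by
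regarding $\cV$ as a sheaf on $Z$. We keep the notation of
\S\ref{sec:collision}, and write $\m$ for the maximal ideal of $\cO_{P,w_0}$.
Local rings are analytic.

\subsection{Opers with regular monodromy}

\begin{lem}\label{lem:sheaf}
We have $\cV=\Wr_*\cF$, where $\cF$ is a maximal Cohen--Macaulay sheaf of rank
$p$ on $\Wr^{-1}(P_0)$, on which $S_j(u)$ acts as multiplication by the
coefficient $q_j(u)$ of $\cD_U$. For $U\in\Wr^{-1}(w_0)$, the generalized
$\cD_U$-eigenspace in $\cV|_{w_0}$ is $\cF_U/\m\cF_U$, and the Gaudin operators
generate the action of $\cO_{Z,U}/\m\cO_{Z,U}$ on it.
\end{lem}

\begin{proof}
Fix $u_0\in\Omega$. Over the affine space $\{w(u_0)\ne0\}\subset P$, each
$U\in Z$ has a unique basis of the form
\[
 (t-u_0)^k+O((t-u_0)^N),\qquad k=0,\dots,N-1 .
\]
Finitely many Taylor coefficients of this basis are the coordinates of an affine
chart of the Grassmannian, in which this part of $Z$ is closed. Since $U$ is the
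kernel of $w^{1/N}\cD_Uw^{-1/N}$, they are polynomials in the Taylor
coefficients at $u_0$ of $w'/w$ and of the $q_j$. Hence the Taylor coefficients
of the $q_j$ generate $\Wr_*\cO_Z$ as an $\cO_P$-algebra over $P_0$.

By Corollary~\ref{cor:generic}, any polynomial relation over $\cO_P$ among these
generators holds for the Taylor coefficients of the $S_j$ on
$P^\circ\cap P_0$, and so on $P_0$. Thus $\cV$ is a module over $\Wr_*\cO_Z$,
that is, $\cV=\Wr_*\cF$ with $\cF$ coherent. Its rank is $p$ by the same
corollary. Each stalk $\cF_U$ is a direct summand of a stalk of $\cV$. So it is
free over $\cO_{P,\Wr U}$ and has depth $n-1=\dim Z$. The remaining assertions
follow by reduction modulo $\m$.
\end{proof}

\begin{lem}\label{lem:smooth}
If $U\in Z$ and $\cD_U$ has regular monodromy, then $Z$ is smooth at $U$.
\end{lem}

\begin{proof}
We use the notation of the proof of Lemma~\ref{lem:quot}. The minimal polynomial
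of $T_1$ or $T_2$ on $U$ has degree $pd$, so $x^{d-1}$ or $y^{d-1}$ is non-zero
on $U'$. By symmetry we may assume that $x^{d-1}e_1\ne0$ in $(U')^*$, where
$e_1,\dots,e_m$ is the basis of $\C[[x,y]]^{\oplus m}$. This is an open
condition. A quotient satisfying it has the basis $e_1,xe_1,\dots,x^{d-1}e_1$,
and it is specified by the free choice of $ye_1\in x\C[x]e_1$ and of
$e_2,\dots,e_m\in\C[x]e_1$. So this open set is an affine space.
\end{proof}

\begin{thm}\label{thm:regular}
Let $\cD$ be an isotypic oper of type $(z,\lambda)$ with regular monodromy. Then
both $\CB(\cD)$ and the $\cD$-eigenspace in $V_\lambda$ have dimension $p$.
\end{thm}

\begin{proof}
Let $w_0$ have divisor $\sum|\lambda_i|z_i$, and write $\cD=\cD_U$. By the two
lemmas and the Auslander--Buchsbaum formula, $\cF_U$ is free of rank $p$ over
$\cO_{Z,U}$. So $E=\cV|_{w_0}[\cD]$ is free of rank $p$ over
$\cO_{Z,U}/\m\cO_{Z,U}$. This ring is an Artinian complete intersection, and
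thus has a one-dimensional socle. It follows that the $\cD$-eigenspaces in $E$
and in $E^*$ have dimension $p$.

Apply the exact functor $M\mapsto M[\cD]$ to a composition series of
$\cV|_{w_0}$. By Proposition~\ref{prop:blocks}(1), only the factors $V_\lambda$
survive. Hence $V_\lambda[\cD]$ is both a submodule and a quotient of $E$, and
the two dimensions in question are at most $p$. They are positive by
Theorem~\ref{thm:spectrum} and divisible by $p$ by Lemma~\ref{lem:gaudin}.
\end{proof}

\subsection{The coprime case}

We first give the opers of type $(z,\lambda)$ a scheme structure. Consider the
opers which are regular off the marked points and have a regular singularity at
$z_i$ with exponents $s_k(\lambda_i)$. They form an affine space. Indeed, $q_j$
is specified by its coefficients of $\xi_i^{k-j}$ for $1\le k\le j-1$ and by an
additive constant, subject to the vanishing of the sum of the residues. We
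eliminate one residue, and assign the weight $k$ to the coefficients of
$\xi_i^{k-j}$ and the weight $j$ to the constant. There are $LN(N-1)/2$
coordinates, and the product of their weights is
\begin{equation}\label{eq:weights}
 \prod_{j=2}^N\frac{j}{j-1}\bigl((j-1)!\bigr)^L
 =N\prod_{i=1}^L\prod_{1\le a<b\le N}(b-a).
\end{equation}
For every $k\ge1$, the coefficient of $\xi_i^{k-j}$ in $q_j$ has weighted degree
at most $k$.

Fix $i$ and write $s_a=s_a(\lambda_i)$. Look for a solution
$\xi_i^{s_a}\sum_{k\ge0}\psi_k\xi_i^k$ with $\psi_0=1$ and with
$\psi_{s_b-s_a}=0$ for $b>a$. The latter normalization can be reached by
subtracting the solutions with higher exponents. The Frobenius recursion
expresses $\psi_k$ as a polynomial of weighted degree at most $k$, and for each
$b>a$ it leaves one equation, of weighted degree at most $s_b-s_a$. Let
$\Op(z,\lambda)$ be the scheme defined by these $LN(N-1)/2$ equations. By
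Proposition~\ref{prop:blocks}(1), the map $q_j\mapsto S_j$ defines a surjection
$\C[\Op(z,\lambda)]\to\cB$.

\begin{thm}\label{thm:coprime}
Suppose that $\gcd(n,N)=1$. Then every oper $\cD$ of type $(z,\lambda)$ is an
eigenvalue, and $\dim\CB(\cD)=N$. Moreover $\cB\cong\C[\Op(z,\lambda)]$, and
$V_\lambda$ is a free module of rank $N$ over this algebra.
\end{thm}

\begin{proof}
Here $p=N$. By Lemma~\ref{lem:quot}, an $N$-dimensional invariant space lies in
a single $\Theta_c$, and $T_1$ has $N$ distinct eigenvalues on it. So every oper
of type $(z,\lambda)$ is isotypic with regular monodromy, and the first
assertion follows from Theorems \ref{thm:spectrum} and \ref{thm:regular}. In
particular $\Op(z,\lambda)$ is finite. By Nakayama's lemma there is a surjection
$\C[\Op(z,\lambda)]^{\oplus N}\to V_\lambda$.

We bound the source by B\'ezout's inequality, as is done in \cite{CL} for $N=3$.
Replace each coordinate of weight $k$ by the $k$-th power of a new variable.
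This multiplies the length of the scheme by \eqref{eq:weights}, and turns
weighted degrees into ordinary degrees. Therefore
\[
 \dim\C[\Op(z,\lambda)]\le
 \frac1N\prod_{i=1}^L\prod_{a<b}\frac{s_b(\lambda_i)-s_a(\lambda_i)}{b-a}
 =\frac1N\dim V_\lambda
\]
by Weyl's dimension formula. So the surjection is an isomorphism.
\end{proof}

\subsection{The XYZ Gaudin model}

Let $N=2$, and let $l_i$ be the spin of $V_{\lambda_i}$. The central characters
considered in \cite[Theorem 2.4]{KT} are given by $\cD=\partial_t^2-q(t)$, where
\[
 q(t)=\sum_{i=1}^Ll_i(l_i+1)\wp(t-z_i)+\sum_{i=1}^L\mu_i\zeta(t-z_i)+\mu_0,
 \qquad\sum_{i=1}^L\mu_i=0 .
\]

\begin{thm}\label{thm:xyz}
If $\psi''=q\psi$ has a logarithmic solution at some $z_i$, then the space of
conformal blocks is zero. Otherwise let $\Gamma\subset PGL_2(\C)$ be the
projective monodromy group. The dimension of the space of conformal blocks is
\[
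 \begin{cases}
 2&\text{if $\sum l_i\notin\Z$},\\
 2&\text{if $\sum l_i\in\Z$ and $\Gamma$ is trivial},\\
 1&\text{if $\sum l_i\in\Z$ and $\Gamma$ is unipotent and non-trivial},\\
 0&\text{if $\sum l_i\in\Z$ and $\Gamma$ is not unipotent}.
 \end{cases}
\]
\end{thm}

\begin{proof}
Only the case of trivial $\Gamma$ is not covered by
Theorems \ref{thm:spectrum}, \ref{thm:regular} and \ref{thm:coprime}. In this
case some $l_i$ is non-zero, since otherwise $\cD$ has constant coefficients and
$\Gamma$ is non-trivial. Omit the factors of spin zero and take
$\lambda_i=(2l_i)$. Then $p=1$, $d=2$ and $f^\lambda=1$. Write $\cD=\cD_U$. By
Lemmas \ref{lem:fiber} and \ref{lem:sheaf} we have
$V_\lambda[\cD]\cong\cF_U/\m\cF_U$. So $\dim\CB(\cD)$ is the minimal number of
generators of $\cF_U$, which we now compute.

The operators $x$ and $y$ vanish on $U$, so $m\ge2$. A nearby point of the Quot
scheme is given by two commuting nilpotent $2\times2$ matrices and $m-2$ vectors
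in $\C^2$. Two such matrices are multiples of one nilpotent matrix. Hence the
pairs form the affine cone $C$ over $\PP^1\times\PP^1$ embedded by $\cO(2,1)$,
which is a normal Cohen--Macaulay threefold. Choose a Stein neighborhood $Z_0$
of $U$ which is the product of a ball in $C$ centered at the vertex and a ball
in $\C^{2m-4}$. Let $Z_0'$ be its smooth locus.

The complement of $Z_0'$ has codimension $3$. By Scheja's extension theorem
\cite{Sch}, restriction from $Z_0$ to $Z_0'$ is bijective on $H^0$ and $H^1$ for
a maximal Cohen--Macaulay sheaf. So $\cF$ is the direct image of the line bundle
$\cF|_{Z_0'}$, and $H^1(Z_0',\cO)=0$. It follows that $\cF$ is determined on
$Z_0$ by its Chern class
\[
 c_1(\cF)\in H^2(Z_0',\Z)=\Z^2/\Z(2,1)\cong\Z ,
\]
where the group is computed by the Gysin sequence. The canonical class in this
group is $(-2,-2)\equiv(2,0)$.

The singular points of the component of $Z$ through $U$ are the pencils of
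sections of the line bundle $\mathcal L$ of degree $m$. A general pencil has no
base point and only simple ramification. So $Z_0$ contains a singular point
$U_1$ whose Wronskian is reduced. On $(\C^2)^{\otimes n}$ the operator
$S_2(u)=-\hat\tau(u)$ is a linear combination of products
$\sigma^{(i)}\sigma^{(j)}$, in which the same Pauli matrix $\sigma$ occurs twice
\cite[\S2]{KT}. It is therefore self-adjoint for the standard bilinear form.
This and the duality for a finite map give isomorphisms of $\cO_{Z,U_1}$-modules
\[
 \cF_{U_1}\cong\Hom_{\cO_{P,\Wr U_1}}(\cF_{U_1},\cO_{P,\Wr U_1})
 \cong\Hom_{\cO_{Z,U_1}}(\cF_{U_1},\omega_{Z,U_1}).
\]
The smooth locus of a small product neighborhood of $U_1$ is homotopy equivalent
to $Z_0'$ by inclusion. Thus $2c_1(\cF)=(2,0)$, and $c_1(\cF)=(1,0)$.

Consequently $\cF$ is, on $Z_0$, the pull-back of the reflexive sheaf on $C$
defined by the module
\[
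 \bigoplus_{k\ge0}H^0\bigl(\PP^1\times\PP^1,\cO(2k+1,k)\bigr).
\]
This module is minimally generated by its part of degree zero, which has
dimension~$2$.
\end{proof}

\begin{example}
For $L=1$ we recover the classical relation between the quantum top and the
Lam\'e equation (cf.\ \cite{ST2}). For integer spin the eigenvalues are the band
edges. For half-integer spin they are the values of the accessory parameter for
which there are no logarithms, and each has a two-dimensional eigenspace.
\end{example}

\begin{example}
Put spin $\frac12$ at $0$ and at the three half periods. The oper with solutions
$(\wp')^{-1/2}$ and $\wp\,(\wp')^{-1/2}$ has trivial $\Gamma$, so it has two
independent conformal blocks although $p=1$. Thus the assumption of regular
monodromy in Theorem~\ref{thm:regular} cannot be dropped.
\end{example}

\section{Concluding remarks}\label{sec:remarks}

We end with a consistency check and some questions which are not settled here.

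\subsection*{Degree of the punctual Quot scheme}
Take $n=mN$. By Corollary~\ref{cor:generic}, the Wronski map has degree
$N^{n-2}$ on each of the $N^2$ components of $Z$. So the variety of quotients of
length $N$ of $\C[[x,y]]^{\oplus m}$ has Pl\"ucker degree $N^{mN-2}$. For $m=1$
this agrees with the Hilbert polynomial $\frac1{kN+1}\binom{(k+1)N}{N}$ of the
punctual Hilbert scheme, found by Haiman \cite{Ha}.

\subsection*{Non-regular monodromy}
Let $N\ge3$ and $\gcd(n,N)>1$, and let $\cD$ be isotypic with non-regular
monodromy. Theorem~\ref{thm:spectrum} shows that $\CB(\cD)\ne0$ and gives the
dimension of the generalized eigenspace, but we have not computed
$\dim\CB(\cD)$. This would require identifying $\cF$ at the singular points of
$Z$, and the answer may depend on $\varepsilon$.

\subsection*{Reducedness}
Chen and Lin \cite{CL} conjecture that for $N=3$, $L=1$ and $3\nmid n$ their
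bound is attained on all but finitely many elliptic curves. By
Theorem~\ref{thm:coprime}, it is attained on a given curve exactly when the
Gaudin operators are diagonalizable. We do not decide this.

\subsection*{Non-critical level}
Up to sign, the residues of $S_2(u)$ are the coefficients of the elliptic
Knizhnik--Zamolodchikov equations in the variables $z_i$ \cite[\S5.2]{KT}. So
Theorem~\ref{thm:spectrum} gives the spectrum of the leading term of these
equations as the level tends to $-N$. It is natural to ask for a description of
the connection itself in terms of the variety $Z$.

\appendix

\section{Laurent expansions of the correlation functions}\label{app:expansion}

We prove Lemma~\ref{lem:insertion}(2) by induction on the PBW filtration of
$\Vac$. It is clear for the vacuum vector. Write $r=r_{a,k}$ and
$r^+=r^+_{a,k}$. Since $\Ind M$ is smooth, $r(t-u)v$ is a finite combination of
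fixed vectors, whose coefficients are meromorphic in $u$ with poles in
$\bigcup_i(z_i+\Lambda)$. Hence \eqref{eq:ward} gives the meromorphy.

Let $a_>$ and $a_<$ be the expansions of $a\otimes(\xi_i-x)^{-k-1}$ in the
regions $|\xi_i|>|x|$ and $|\xi_i|<|x|$. The definition of the normal ordering
gives
\[
 Y_i(a[-k-1]\Phi,x)=a_>\,Y_i(\Phi,x)-Y_i(\Phi,x)\,a_< .
\]
The Taylor coefficients in $x$ of $r(t-z_i-x)$ belong to $\gout$. This series
has the expansion $a_>+r^+(\xi_i-x)$ at $z_i$. Let $r'$ be the sum of its
expansions at the other marked points. In the coinvariants we may then replace
the leftmost factor $a_>$ by $-r^+(\xi_i-x)-r'$. The operator $r'$ commutes with
$Y_i(\Phi,x)$, and the commutator formula for vertex operators gives
\[
 [r^+(\xi_i-x),Y_i(\Phi,x)]=Y_i(r^+(\xi)\Phi,x).
\]
Therefore
\[
 [Y_i(a[-k-1]\Phi,x)v]
 =-[Y_i(r^+(\xi)\Phi,x)v]
  -\bigl[Y_i(\Phi,x)\bigl(a_<+r^+(\xi_i-x)+r'\bigr)v\bigr].
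\]
Here $(a_<+r^+(\xi_i-x)+r')v$ is the Laurent expansion of $r(t-u)v$ at
$u=z_i+x$. By the induction hypothesis, the right-hand side is the expansion of
the right-hand side of \eqref{eq:ward}. This completes the induction.

\section{A lemma on binomial coefficients}

\begin{lem}\label{lem:gcd}
An integer which divides $\prod_i\binom N{k_i}$ for all decompositions
$n=\sum k_i$ with $1\le k_i\le N$ divides $p=N/\gcd(n,N)$.
\end{lem}

\begin{proof}
Let $\ell$ be a prime, let $v$ be the $\ell$-adic valuation, and put $a=v(N)$.
We have $v(N-j)=v(j)$ for $0<j<\ell^a$. Hence
\[
 v\Bigl(\binom Nk\Bigr)
 =v\Bigl(\frac Nk\prod_{j=1}^{k-1}\frac{N-j}{j}\Bigr)=a-v(k)
 \qquad(1\le k\le\ell^a).
\]
Decompose $n$ into parts equal to $\ell^a$ and at most one smaller part $r>0$.
If there is no smaller part, the product has valuation $0=v(p)$. Otherwise it
has valuation $a-v(r)=a-v(n)=v(p)$.
\end{proof}

\end{document}
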